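\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The uniqueness problem for tangent maps]
{The loop group approach to the uniqueness problem for tangent maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a compact symmetric space, for instance a round sphere. We show that a stationary harmonic map from a domain of $\R^3$ to $N$ has a unique tangent map and a unique tangent energy measure at every point, whether or not energy concentrates in the blow-up.
\end{abstract}

\maketitle

\section{Introduction}

Simon [S] proved that a harmonic map into a real analytic manifold has a unique tangent map at a point where one blow-up sequence converges smoothly away from the origin. White [W] showed that analyticity cannot be dropped. In dimension three, Simon's hypothesis holds at every point of an energy minimizing map ([SU]). Whether tangent maps are unique for maps which are only stationary is a long-standing question. As far as we know, it has been open even for maps from $B^3$ to $S^2$.

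Let $N$ be a compact Riemannian manifold and let $\Omega\subset\R^3$ be open. A weakly harmonic map $u\in W^{1,2}(\Omega,N)$ is called stationary if its energy is also critical for compactly supported variations of the domain. Fix $x_0\in\Omega$ and put $u_r(x)=u(x_0+rx)$. Weak limits of $u_r$ and of $\frac12|Du_r|^2dx$ along a sequence $r\to0$ are called tangent maps and tangent energy measures.

We write $u(s,\omega)=u(x_0+e^{-s}\omega)$ for $\omega\in S^2$, denote by $\nabla$ the derivative in $\omega$, and set
$$
\Theta(s)=\frac{e^s}{2}\int_{B_{e^{-s}}(x_0)}|Du|^2dx,\qquad k(s)=\int_{S^2}|u_s|^2 .
$$
Radial variations give the monotonicity formula in the following localized form.

\begin{proposition}(cf. [P], [L])
If $u$ is stationary and $\phi$ is a Lipschitz function on $S^2$, then in the sense of distributions
\begin{equation}\label{mono}
\frac{d}{ds}\int_{S^2}\frac{\phi}{2}\,(|\nabla u|^2-|u_s|^2)
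=-\int_{S^2}\phi|u_s|^2-\int_{S^2}\langle u_s,du(\nabla\phi)\rangle .
\end{equation}
For $\phi=1$ the integral on the left equals $\Theta(s)$ almost everywhere, and $\Theta'=-k$.
\end{proposition}

The obstacle to uniqueness is concentration of energy. By the work of Lin [L], a tangent energy measure is the energy of a tangent map plus a defect measure, which in dimension three is carried by finitely many rays. The density of the defect is a sum of energies of harmonic spheres ([LR] for sphere targets, [NV] in general). Recent examples show that a tangent map need not be stationary ([LW], in dimension five) and that singular sets can have codimension two ([JLY]). Uniqueness is known for weakly holomorphic maps ([CR]). For maps of surfaces, \L ojasiewicz inequalities which allow bubbling were found by Topping [T], Rupflin [R] and Waldron [Wa]. They require the tension field to be small in $L^2$, and the monotonicity formula gives no such bound for the maps $u(s,\cdot)$.

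We prove here that {\it if $N$ is a compact symmetric space, then at every point of a stationary harmonic map $\Omega\subset\R^3\to N$ the tangent map and the tangent energy measure are unique.} The same is true at infinity for maps of $\R^3$ with linear energy growth. The precise statement is Theorem \ref{main}.

The last step of the proof follows the pattern of the paper of Han and Li [HL] on the symplectic mean curvature flow. They use the topological invariance of the integral of the K\"ahler form to make an excess decay. From the decay they get a space-time $L^1$ bound for the velocity, and this bound keeps the localized densities from moving, so that a local regularity theorem applies. For us the velocity is $u_s$. The new estimate which makes the excess decay is
$$
\dist(\Theta(s),\mathcal E)\leq C\,(\Theta(s)-\Theta(s+4))^{\gamma},\qquad \gamma>\tfrac12 ,
$$
where $C$, $\gamma$ and the finite set $\mathcal E$ depend only on $N$ and an energy bound. It leads to
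$$
\int_s^\infty\|u_s\|_{L^2(S^2)}\leq Cs^{-\beta},\qquad\beta>0 .
$$

To obtain it we lift a slice of $u$, up to a small error, to holomorphic curves in the Grassmannian of a Hilbert space. The integral of the K\"ahler form over such a curve is its degree, and it is bounded by the energy. This allows us to replace the slice by rational maps of bounded degree, for which the inequality is a problem of real algebraic geometry. For exactly harmonic spheres the lift is due to Uhlenbeck [U] and Segal [Se], and the resulting quantization of energy to Valli [V]. The use of good slices and of a conservation law on the necks is in the spirit of [LR].

We do not treat general analytic targets or higher dimensional domains, and we do not show that the singular points are isolated.

\section{The uniqueness theorem and its proof}

We shall use the local regularity theorem of Bethuel [B], proved by Evans [E] for spheres.

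\begin{theorem}\label{reg}
There is $\varepsilon_0>0$, depending on $N$, with the following property. If $u$ is stationary in $B_t(x)\subset\R^3$ and $t^{-1}\int_{B_t(x)}|Du|^2\leq\varepsilon^2\leq\varepsilon_0^2$, then $u$ is smooth in $B_{t/2}(x)$, and $t^j|D^ju|\leq C_j\varepsilon$ there for all $j\geq1$. Every stationary map is smooth outside a closed set of one-dimensional measure zero.
\end{theorem}

A compact connected symmetric space has a totally geodesic isometric immersion into a product $G$ of unitary groups $U(n_j)$, with a metric $\sum c_j\operatorname{Re}\operatorname{tr}(X_j^*Y_j)$, $c_j>0$. Indeed, the Cartan map is such an immersion into a compact connected group with a bi-invariant metric. That metric is a positive combination of the trace forms of the adjoint representations on the simple ideals and of finitely many characters, because a positive definite quadratic form is a positive combination of squares of rational linear forms. For a sphere one can take $x\mapsto I-2xx^T$.

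Composing $u$ with the immersion changes neither $\Theta$ nor stationarity. The composition is harmonic off the singular set, which has zero capacity, so it is weakly harmonic. Up to Proposition \ref{loj} we may therefore assume that $N=G$. The tension field of a map $v$ into $G$ satisfies $v^{-1}\tau(v)=\dv(v^{-1}dv)$.

For a map $v$ of a surface, let $S_{ij}=\langle v_i,v_j\rangle-\frac12|\nabla v|^2g_{ij}$. This tensor is trace free and $\dv S=\langle\tau(v),dv\rangle$. Let $\eta(s)$ have compact support, and let $\phi$ and $X$ be a function and a vector field on $S^2$. Testing the harmonic map equation with $e^s\eta\phi$, and stationarity with $e^s\eta X$, gives
\begin{equation}\label{cons}
\iint\eta\,u^{-1}du(\nabla\phi)=-\iint(\eta'+\eta)\,\phi\,u^{-1}u_s ,
\end{equation}
\begin{equation}\label{stat}
\iint\eta\,\langle S,\nabla X\rangle=\iint\Big(\frac\eta2|u_s|^2\dv X-(\eta'+\eta)\langle u_s,du(X)\rangle\Big),
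\end{equation}
where $S$ is the tensor of $u(s,\cdot)$.

We now describe the maps which will arise from slices. Identify $S^2$ with $\C\cup\{\infty\}$. When the coordinate $z$ is in use, $\nabla$ and $\tau$ refer to the flat metric. We write $E(v)=\frac12\int|\nabla v|^2$, and $\Gamma(a,R)$ for the boundary of the disc $\D(a,R)$. Given a finite set $Z\subset\C$, put $\rho(z)=\dist(z,Z)$. Call $\Gamma(a,R)$ {\it $M$-clear} if $a\in Z$, $M\geq4$, and no $b\in Z$ satisfies $R/M<|b-a|<MR$. On such a circle $\frac34R\leq\rho\leq R$. With $\mathbf n$ the outer normal, define
$$
\mathcal F=\int_{\Gamma(a,R)}S(\mathbf n,\cdot)\in\R^2,\qquad
\mathcal P=\int_{\Gamma(a,R)}S(\mathbf n,z-a)\in\R .
$$

Let $K$ be an integer, let $0<\delta\leq\frac12$, and suppose that $0\in Z$ and $2\leq\#Z\leq K$. Put
$$
\sigma=(\rho+\delta^K)^{-1}\ \text{ for }|z|\leq4,\qquad \sigma=|z|^{-3/2}\ \text{ for }|z|>4 .
$$
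Then $\rho\sigma\leq1$ and $\int_\C\sigma^2\leq C\log(1/\delta)$. We say that a smooth map $v:S^2\to G$ is {\it $(K,\delta)$-balanced} if, for some such $Z$,
\begin{equation}\label{b1}
|\nabla v|\leq K\sigma,\qquad|\tau(v)|\leq K\delta\sigma^2,
\end{equation}
and on every $M$-clear circle $\Gamma(a,R)$
\begin{equation}\label{b2}
R|\nabla v|\leq K(M^{-\frac12}+\delta),\quad R|\mathcal F|\leq K\delta,\quad
|\mathcal P|\leq K\delta(M^{-\frac12}+\delta^{\frac12}).
\end{equation}

The first step expresses $\Theta$ through the energies of balanced maps.

\begin{proposition}\label{slice}
For each $\Lambda$ there are $K$ and $\delta_0>0$ such that the following holds. Suppose that $u:B_1\to G$ is stationary, $\Theta(0)\leq\Lambda$, and $\Theta(0)-\Theta(4)\leq\delta^2$ with $0<\delta\leq\delta_0$. Then there are at most $K$ maps $w_i$, all $(K,\delta)$-balanced, with $|\Theta(0)-\sum E(w_i)|\leq K\delta^2$. Each of them also satisfies
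\begin{equation}\label{extra}
E(w_i)\leq K,\quad|\nabla\tau(w_i)|\leq K\delta\sigma^3,\quad
\operatorname{supp}\nabla w_i\subset\{|z|\leq1\}.
\end{equation}
\end{proposition}

{\it Proof: Step 1. The slice.} For $s_0\in[1,3]$ let $Q_t(\omega)=(s_0-t,s_0+t)\times B_t(\omega)$, where $B_t(\omega)\subset S^2$ is a geodesic disc, and let
$$
k_*(\omega)=\sup_{t>0}\ t^{-3}\int_{Q_t(\omega)\cap\{0<s<4\}}|u_s| .
$$
We have $\int_0^4k\leq\delta^2$. By the Hardy--Littlewood inequalities and Theorem \ref{reg}, we can choose $s_0$ so that $u$ is smooth near $\{s_0\}\times S^2$ and
\begin{equation}\label{good}
\int_{S^2}k_*^2\leq C\delta^2,\qquad\int_{s_0-t}^{s_0+t}k\leq C\delta^2t\quad(0<t\leq1).
\end{equation}
Put $w=u(s_0,\cdot)$. Since $k(s_0)\leq C\delta^2$, we have $E(w)=\Theta(0)+O(\delta^2)$. If $0\leq\phi\leq1$ and $|\nabla\phi|\leq C/t$, then integration of (\ref{mono}) from $s_0$, using $\int_{S^2}|\nabla u|^2\leq2\Lambda+k$, gives
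\begin{equation}\label{local}
\frac1{2t}\int_{s_0-t}^{s_0+t}\!\!\int_{S^2}\phi\,(|\nabla u|^2+|u_s|^2)\leq\int_{S^2}\phi|\nabla w|^2+C\delta .
\end{equation}

Let $\varepsilon$ be a small number, to be fixed in Step 2 in terms of $G$ alone. Let $t(\omega)$ be the largest $t\leq1$ with $\int_{B_{2t}(\omega)}|\nabla w|^2\leq\varepsilon^2$. It has a positive lower bound because $w$ is smooth. Among the discs $B_{2t(\omega)}(\omega)$ with $t(\omega)<1$, select successively one which is disjoint from those already selected and whose radius is at most twice the infimum of the available radii. This stops after at most $2E(w)/\varepsilon^2$ steps. Choose a stereographic coordinate $z$ with $\infty$ at a definite distance from the selected centres. Let $Z$ consist of the centres and the points $0$ and $1$. Then $Z\subset\D(0,R_0)$, and $\#Z$ and $R_0$ are bounded in terms of $\Lambda$ and $\varepsilon$.

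Every disc of the family meets a selected disc of at most twice its radius. Hence $t:=\frac16\dist_{S^2}(\omega,Z)\leq t(\omega)$ for all $\omega$. For small $\delta$, (\ref{local}) allows us to apply Theorem \ref{reg} in $Q_t(\omega)$. We then apply interior estimates to the linearized equation, which $u_s$ satisfies. On $Q_{t/4}(\omega)$ we obtain, for $j\geq1$,
\begin{equation}\label{der}
t^j|D^ju|\leq C_j\varepsilon,\qquad
t^j|D^{j-1}u_s|\leq C_jt^{-2}\int_{Q_t(\omega)}|u_s|\leq C_j\delta .
\end{equation}
The tension of $w$ in the round metric is the tangential part of $u_s-u_{ss}$. Since $\rho\leq|z|$, we have $\rho/(1+|z|^2)\leq Ct$ with an absolute constant. So in the coordinate $z$
\begin{equation}\label{derz}
\rho^j|\nabla^jw|\leq C_j\varepsilon,\qquad\rho^{j+1}|\nabla^{j-1}\tau(w)|\leq C_j\delta ,
\end{equation}
where $C_j$ depends only on $G$ and $j$. With a constant depending also on $R_0$,
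\begin{equation}\label{far}
|\nabla w|\leq C|z|^{-2},\qquad|\tau(w)|\leq C\delta|z|^{-4}\qquad(|z|\geq2R_0).
\end{equation}

{\it Step 2. Decay along necks.} Fix $a\in Z$. Put $q(R,R')=\min(R/R',R'/R)$ and
$$
m(R)=R\max_{\Gamma(a,R)}|\nabla w|,\qquad\kappa(R)^2=\int_{S^2}q(R,|z-a|)\,k_*^2 .
$$
Then
\begin{equation}\label{kappa}
\kappa\leq C\delta,\qquad\int_0^\infty\kappa^2\frac{dR}R\leq C\delta^2,\qquad
q(R,R')^{\frac12}\kappa(R')\leq\kappa(R).
\end{equation}
We claim that for every $M$-clear circle
\begin{equation}\label{neck}
m(R)\leq CM^{-\frac12}+C\kappa(R).
\end{equation}
If $MR>4R_0$, then all of $Z$ lies within $R/M$ of $a$. Thus $M\leq2R$, and the claim follows from (\ref{derz}) and (\ref{far}).

Consider a $4$-clear circle $\Gamma=\Gamma(a,R)$ with $R\leq4R_0$, and let $J=(s_0-cR,s_0+cR)$ with $c$ small. For each $\omega'$ in the annulus $R\leq|z-a|\leq2R$, the cylinder $Q_{CR}(\omega')$ contains $J\times\D(a,R)$ and all the $Q_t(\omega)$ of (\ref{der}) with $\omega\in\Gamma$. The integral of $|u_s|$ over any of these sets is therefore at most $CR^2\kappa(R)$. By (\ref{der}),
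\begin{equation}\label{us}
R|u_s|+R^2|Du_s|\leq C\kappa(R)\quad\text{on }J\times\Gamma .
\end{equation}
In particular $R^2|\tau(w)|\leq C\kappa(R)$ on $\Gamma$.

Choose $\eta\geq0$ supported in $J$, with $\int\eta=1$ and $|\eta'|\leq CR^{-2}$. Since $u$ is smooth near $J\times\Gamma$, we may let $\phi$ in (\ref{cons}) tend to the characteristic function of $\D(a,R)$. The $\eta$-average of $\int_\Gamma u^{-1}\partial_{\mathbf n}u$ is then seen to be $O(\kappa(R))$. By (\ref{us}), this integral varies by $O(\kappa(R))$ over $J$. Hence
$$
\Big|\int_\Gamma w^{-1}\partial_{\mathbf n}w\Big|\leq C\kappa(R).
$$
Also $\int_\Gamma w^{-1}dw=\int_\Gamma(w^{-1}-w(z_0)^{-1})dw=O(m(R)^2)$, where $z_0\in\Gamma$. So the function $f=(z-a)w^{-1}w_z$ has mean value $O(m^2+\kappa)$ on $\Gamma$, and it satisfies $R|f_{\bar z}|=O(m^2+\kappa)$ there. Note that $\max_\Gamma|f|=m/2$.

Let $L\geq2$, and suppose that this discussion applies to all radii in $[R/L,LR]$. On the corresponding annulus, the Cauchy transform of $f_{\bar z}$ is $O(L^2\sup(m^2+\kappa))$. The remainder of $f$ is holomorphic. By its Laurent expansion, it differs on $\Gamma$ from its mean by at most $4/L$ times its supremum. Therefore
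\begin{equation}\label{three}
m(R)\leq C_G(L^{-1}+L^2\varepsilon)\sup_{[R/L,LR]}m+C\kappa(R),
\end{equation}
where $C_G$ depends only on $G$. We fix $L$, and then $\varepsilon$, so that the first coefficient is at most $\frac12L^{-1/2}$.

Now let $\Gamma(a,R)$ be $M$-clear with $MR\leq4R_0$. Let $m_*$ be the maximum of $q(R,R')^{1/2}m(R')$ for $R'\in[4R/M,MR/4]$. If it is attained within a factor $L$ of an endpoint, then $m_*\leq CM^{-1/2}$. Otherwise (\ref{three}) and (\ref{kappa}) give $m_*\leq\frac12m_*+C\kappa(R)$. Since $m(R)\leq m_*$, (\ref{neck}) follows.

{\it Step 3. The integrals $\mathcal F$ and $\mathcal P$.} We check that $w$ satisfies (\ref{b2}) for large $K$. The first inequality follows from (\ref{neck}). If $R>4R_0$, we apply the divergence theorem outside the circle and use (\ref{far}). This gives $R|\mathcal F|+|\mathcal P|\leq C\delta R^{-3}\leq C\delta/M$.

Let $R\leq4R_0$. Take for $X$ a constant field of length $R$, or the field $z-a$, and cut it off at $\Gamma$. These fields are conformal, so the left side of (\ref{stat}) is the $\eta$-average of $-\int_\Gamma S(\mathbf n,X)$. By (\ref{us}), this boundary integral differs from its value at $s_0$ by $O(\delta(m(R)+\delta))$. By (\ref{good}), the right side of (\ref{stat}) is bounded by
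$$
C\delta^2+C\delta\Big(\frac1R\int_J\int_{\D(a,R)}\frac{|X|^2}{R^2}|\nabla u|^2\Big)^{1/2}.
$$
For the constant fields we get $R|\mathcal F|\leq C\delta$.

For $X=z-a$, use (\ref{local}) with $\phi=\min\{|z-a|^2/R^2,(2-|z-a|/R)_+\}$. We may assume $M\geq8$, since otherwise the bound $C\delta$ suffices. By (\ref{neck}),
$$
\int\phi|\nabla w|^2\leq\frac C{M^2}+C\int_{4R/M}^{2R}\frac{R'^2}{R^2}
\Big(\frac R{MR'}+\delta^2\Big)\frac{dR'}{R'}\leq C(M^{-1}+\delta^2).
$$
Thus $|\mathcal P|\leq C\delta(M^{-1/2}+\delta^{1/2})$.

{\it Step 4. Removal of the long necks.} Let $\mathcal I$ be the union of the intervals $[\delta^2|a-b|,\delta^{-2}|a-b|]$ over distinct $a,b\in Z$. Let $(R',R'')$ be a component of $(0,\infty)\setminus\mathcal I$. All distances in $Z$ are at most $\delta^2R'$ or at least $\delta^{-2}R''$. So $|a-b|\leq R'$ is an equivalence relation on $Z$. Choose a point $a$ in each class and remove the annulus $R'<|z-a|<R''$. Its circle of radius $R$ is $M$-clear with $M=\delta^{-2}\min(R/R',R''/R)$. By (\ref{neck}) and (\ref{kappa}), the annulus carries energy $O(\delta^2)$, however long it is.

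Apart from $Z$ and $\infty$, a bounded number of pieces remain. Each piece belongs to a component $[R_-,R_+]$ of $\mathcal I$. It is a disc of radius $R_+$ from which some discs of radius $R_-$ have been removed, all centred in $Z$, and $R_+/R_-\leq\delta^{-C}$. Near each boundary circle, on a collar of fixed modulus, (\ref{neck}) gives $\rho|\nabla w|\leq C\delta$. Interior estimates and (\ref{derz}) then give $\rho^j|\nabla^jw|\leq C\delta$ for $1\leq j\leq3$.

In each collar replace $w$ by $w(z_0)\exp(\chi\log(w(z_0)^{-1}w))$, where $z_0$ is a point of the collar and $\chi$ is a cut-off function which vanishes near the boundary of the piece. Extend by constants. We obtain maps $w_i:S^2\to G$ with $\sum E(w_i)=E(w)+O(\delta^2)$ and
$$
\rho|\nabla w_i|\leq C,\qquad\rho^2|\tau(w_i)|+\rho^3|\nabla\tau(w_i)|\leq C\delta .
$$
Moreover $\rho\geq R_-/2$ on the support of $\nabla w_i$.

We keep the same set $Z$ for every $w_i$. A clear circle which meets a collar has radius $R$ comparable to $R_-$ or $R_+$, so it is $c\delta^{-2}$-clear. Then $R|\nabla w_i|\leq C\delta$ on the whole circle, which implies (\ref{b2}). Near any other clear circle, $w_i$ is constant or equal to $w$. Finally, translate and dilate the disc of radius $R_+$ to the unit disc. The estimates are invariant under this change, and for large $K$ they give (\ref{b1}), (\ref{b2}) and (\ref{extra}). \hfill Q.E.D.

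\medskip
Let $\mathcal R_d$ be the set of maps $S^2\to G$ of the form $p_1/p_2$, where $p_1$ is a matrix of polynomials on $\R^3\supset S^2$, $p_2$ is a polynomial which is positive on $S^2$, and all degrees are at most $d$. We next replace the $w_i$ by such maps.

\begin{proposition}\label{rational}
For each $K$ there are $d$ and $C$ with the following property. Let $\delta$ be sufficiently small and put $\delta'=\delta|\log\delta|^C$. If $w$ is $(K,\delta)$-balanced and satisfies (\ref{extra}), then there is a $(2K,\delta')$-balanced map $v\in\mathcal R_d$ with $|E(v)-E(w)|\leq\delta'^2$.
\end{proposition}

{\it Proof:} We write $\lesssim$ for an inequality which holds up to a factor $C|\log\delta|^C$. It is enough to find $v\in\mathcal R_d$ with
\begin{equation}\label{close}
|v-w|\lesssim\delta,\qquad|\nabla(v-w)|\lesssim\delta\sigma,\qquad|\tau(v)|\lesssim\delta\sigma^2 .
\end{equation}
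Indeed, on an $M$-clear circle the quantities $R\mathcal F$ and $\mathcal P$ then change by $\lesssim\delta(M^{-1/2}+\delta)$. Since $\delta'^{2K}\leq\delta^K$, the map $v$ is $(2K,\delta')$-balanced. Also
$$
E(v)-E(w)=-\frac12\int\langle\Delta v+\Delta w,v-w\rangle .
$$
The part of $\Delta v$ normal to $G$ at $v$ is $O(|\nabla v|^2)$, that of $v-w$ is $O(|v-w|^2)$, and the same holds at $w$. So the difference of the energies is $\lesssim\delta^2$.

We can work in each factor of $G$ separately. Thus let $G=U(n)$, and translate so that $w=1$ outside the unit disc.

{\it Step 1. A holomorphic frame.} Let $\mathcal A$ be the Banach algebra of matrix valued $H^1$ functions of $\lambda\in S^1$, with norm $\|\cdot\|$. Let $\mathcal A_+$ be the subalgebra with no negative Fourier modes, and let $X_-$ denote the negative part of $X\in\mathcal A$. To a skew-Hermitian $1$-form $\alpha$ on $\C$ we associate the skew-Hermitian form
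$$
A(\alpha)=\frac{1-\lambda^{-1}}2\,\alpha_zdz+\frac{1-\lambda}2\,\alpha_{\bar z}d\bar z .
$$
Its curvature $F=\partial_zA_{\bar z}-\partial_{\bar z}A_z+[A_z,A_{\bar z}]$ equals
\begin{equation}\label{curv}
\frac{\lambda^{-1}-\lambda}8\dv\alpha+\frac{2-\lambda-\lambda^{-1}}4
\big(\partial_z\alpha_{\bar z}-\partial_{\bar z}\alpha_z+[\alpha_z,\alpha_{\bar z}]\big).
\end{equation}
Take $\alpha=w^{-1}dw$ and $A=A(\alpha)$. Then $F=\frac18(\lambda^{-1}-\lambda)w^{-1}\tau(w)$.

Write $z=x+iy$, and solve $\partial_xg_0=g_0A_x$ with $g_0=1$ for $x\leq-1$. The loop $g_0$ is unitary. On each horizontal line $\int|\nabla w|dx\lesssim1$, so differentiation in $\lambda$ shows that $\|g_0^{\pm1}\|\lesssim1$. The form $g_0Ag_0^{-1}-dg_0\,g_0^{-1}$ has no $dx$ component, and its curvature is $g_0Fg_0^{-1}$. Its norm is therefore $\lesssim\psi(y)$, where
$$
\psi(y)=\int|\tau(w)|dx\leq C\delta\sum_{b\in Z}(|y-\operatorname{Im}b|+\delta^K)^{-1}.
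$$
For $x\geq1$ we have $g_0=g_1(y)$, with $g_1=1$ for $|y|\geq1$ and $\|g_1'\|\lesssim\psi$. So $\|g_1-1\|\lesssim\delta$.

Let $\chi(x)$ increase from $0$ to $1$ on $[1,2]$, and put
$$
g=\exp(-\chi\log g_1)\,g_0,\qquad\tilde A=gAg^{-1}-dg\,g^{-1}.
$$
Then $g$ is unitary, $g|_{\lambda=1}=1$, $g|_{\lambda=-1}=w$, and $g=1$ outside $[-1,2]\times[-1,1]$. Since $\|\tilde A\|\lesssim\psi+\delta$,
$$
\sup_z\int_\C\frac{\|\tilde A(\zeta)\|}{|z-\zeta|}\lesssim
\sup_{y_0}\int_{-1}^1(\psi+\delta)\Big(1+\log^+\frac1{|y-y_0|}\Big)dy\lesssim\delta .
$$
The Cauchy transform and a Neumann series now give a solution $h:\C\to\mathcal A$ of $h_{\bar z}=h\tilde A_{\bar z}$ with $\|h-1\|\lesssim\delta$. It is smooth, and holomorphic on $3\leq|z|\leq\infty$. The frame $\Psi=hg$ satisfies
$$
\Psi^{-1}d\Psi=A+\xi\,dz
$$
for some $\xi:\C\to\mathcal A$. Flatness of this form says that $\partial_{\bar z}(\Psi\xi\Psi^{-1})=\Psi F\Psi^{-1}$.

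As $\xi$ vanishes at infinity, $\Psi\xi\Psi^{-1}$ is the Cauchy transform of $\Psi F\Psi^{-1}$. Put $\tilde\rho=\rho+\delta^K$, and split the Cauchy integral at $|\zeta-z|=\tilde\rho(z)/2$. Since $\|F\|\lesssim\delta\tilde\rho^{-2}$ and $\int\|F\|\lesssim\delta$, we get $\|\xi\|\lesssim\delta/\tilde\rho$. It follows that $\|\nabla(\Psi F\Psi^{-1})\|\lesssim\delta\tilde\rho^{-3}$. The interior estimate for $\partial_{\bar z}$ then gives $\|\nabla\xi\|\lesssim\delta\tilde\rho^{-2}$. For $|z|\geq4$ we have $\xi=h^{-1}h_z$, and Cauchy's estimates give $|z|^2\|\xi\|+|z|^3\|\nabla\xi\|\lesssim\delta$. In all cases
\begin{equation}\label{xi}
\|\xi\|\lesssim\delta\sigma,\qquad\|\nabla\xi\|\lesssim\delta\sigma^2 .
\end{equation}

{\it Step 2. The map $v$.} The real Banach space $\mathcal A$ is the direct sum of $\mathcal A_+$ and the space of skew-Hermitian loops which vanish at $\lambda=1$. The projection on the latter is
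$$
\mathcal LX=X_--(X_-)^*-\big(X_--(X_-)^*\big)\big|_{\lambda=1}.
$$
By the inverse function theorem $g^{-1}hg=UP$, where $U$ is unitary, $U|_{\lambda=1}=1$, and $P^{\pm1}\in\mathcal A_+$. Both factors are smooth on $S^2$, and $\|U-1\|+\|P-1\|\lesssim\delta$. Put
$$
\Phi=gU=\Psi P^{-1},\qquad v=\Phi|_{\lambda=-1}.
$$
Then $|v-w|\lesssim\delta$. The identity
$$
P(A+\xi\,dz)P^{-1}=\Phi^{-1}d\Phi+dP\,P^{-1}
$$
is the decomposition of its left side in the direct sum. Hence $\|\nabla P\|\lesssim\sigma$. If $P_0$ is the constant Fourier coefficient of $P$ and $\alpha'_z=P_0\alpha_zP_0^{-1}$, we also get
\begin{equation}\label{neg}
(\Phi^{-1}d\Phi)_-=\big(-\tfrac12\lambda^{-1}\alpha'_z+(P\xi P^{-1})_-\big)dz .
\end{equation}
Let $\alpha'$ be the skew-Hermitian form with $dz$ component $\alpha'_z$. Then
$$
\Phi^{-1}d\Phi=A(\alpha')+e,\qquad e=\mathcal L(P\xi P^{-1}dz).
$$
By (\ref{xi}), $|\alpha'-\alpha|+\|e\|\lesssim\delta\sigma$ and $\|\nabla e\|\lesssim\delta\sigma^2$. As $\Phi^{-1}d\Phi$ is flat, the curvature of $A(\alpha')$ is $\lesssim\delta\sigma^2$. Subtracting the values of (\ref{curv}) at $\lambda=i$ and $\lambda=-i$, we find $|\dv\alpha'|\lesssim\delta\sigma^2$. Since $v^{-1}dv=\alpha'+e|_{\lambda=-1}$, this proves (\ref{close}).

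{\it Step 3. Rationality.} Let $H=L^2(S^1,\C^n)$, with its Fourier basis, and let $H_+$ be the Hardy space. Loops in $\mathcal A$ act on the Hilbert--Schmidt Grassmannian of $H$. The Pl\"ucker coordinates embed this Grassmannian holomorphically in the projective space of $\ell^2$, and the Fubini--Study metric restricts to the Hilbert--Schmidt metric ([PS], Chapter 7).

Put $W(z)=\Phi(z)H_+$. After translation by $\Phi^{-1}$, the derivative of $W$ is the Hankel operator $H_+\to H_+^\perp$ with symbol (\ref{neg}). This is of type $(1,0)$, so $W$ is a holomorphic curve defined on all of $S^2$. Its area is at most $C\int(|\nabla w|^2+\|\xi\|^2)\leq C(K)$. The area is the integral of the K\"ahler form, and so it is a fixed multiple of the degree. Thus the Pl\"ucker vector of $W$ can be taken to be a nowhere vanishing $\ell^2$-valued polynomial $f(z)$, of degree $d_0\leq C(K)$.

Let $\pi_W$ be the orthogonal projection on $W$. For an elementary matrix $X$ we have
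$$
\operatorname{tr}(X\pi_W)=\langle\hat Xf,f\rangle/|f|^2 ,
$$
where $\hat X$ is $X$ acting as a derivation of the exterior product. In finite dimensions this is seen by writing $f$ as a product of orthogonal vectors. It extends by density, since $\hat X$ is a signed partial permutation of the coordinates and hence bounded. So the matrix entries of $|f|^2\pi_W$ lie in the finite dimensional space $V$ of polynomials of degree at most $d_0$ in each of $z$ and $\bar z$.

The operator $\pi_W-\lambda\pi_W\lambda^{-1}$ is the projection on $\Phi\,\C^n$. If $\Phi=\sum\Phi_j\lambda^j$, its blocks are $\Phi_j\Phi_l^*$. Since $\Phi|_{\lambda=1}=1$, we have
$$
v=\sum_{j,l}(-1)^j\Phi_j\Phi_l^* ,
$$
and the series converges absolutely. The entries of $|f|^2v$ therefore lie in $V$. After division by $(1+|z|^2)^{d_0}$, the elements of $V$ become polynomials of degree at most $d_0$ on $S^2\subset\R^3$, and $|f|^2$ becomes a positive one. Hence $v\in\mathcal R_{d_0}$. \hfill Q.E.D.

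\medskip
Fix $K$ and $d$. Let $T$ be the set of all $(p_1,p_2,Z,\delta)$ for which $v=p_1/p_2\in\mathcal R_d$ is $(K,\delta)$-balanced with respect to $Z$. The quantities $\mathcal F$ and $\mathcal P$ are integrals over a circle of rational functions without poles on it. By the residue theorem they are semialgebraic functions of $p_1,p_2,a,R$. So $T$ is semialgebraic, by the Tarski--Seidenberg theorem.

Below, subanalytic means globally subanalytic. We use definable choice for this class, and the fact that a subanalytic function of $t>0$ has a convergent Puiseux expansion at $0$ (see [DM]). We first estimate the energy along a curve in $T$.

\begin{proposition}\label{curve}
Along a subanalytic curve $(v_t,Z_t,\delta_t)$ in $T$ with $\delta_t\to0$ as $t\to0^+$, there are $C$ and $\epsilon>0$ such that for small $t$
$$
\Big|\frac d{dt}E(v_t)\Big|\leq C\delta_t\,t^{\epsilon-1}.
$$
\end{proposition}

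{\it Proof:} The number $\epsilon$ may decrease during the proof, and a dot denotes $\partial/\partial t$. For small $t>0$, $v$ is smooth in $(t,z)$ and $\dot E=-\int\langle\tau(v),\dot v\rangle$.

For distinct $a,b\in Z$ write $a-b=c_{ab}t^{\nu_{ab}}+\cdots$ with $c_{ab}\neq0$. Let $\nu_1<\dots<\nu_m$ be the exponents which occur. Choose a rational $\eta>0$ such that $2\eta<\nu_{l+1}-\nu_l$ for all $l$, and
\begin{equation}\label{puis}
\dot a-\dot b=\frac{\nu_{ab}}t(a-b)+O(t^{\nu_{ab}+2\eta-1}).
\end{equation}
Put $r_0=t^{\nu_1-\eta}$, and $r_l=t^{\nu_l+\eta}$ for $1\leq l\leq m$. A cluster of level $l$ is a class of the equivalence relation $|a-b|=o(r_l)$ on $Z$. The only cluster of level $0$ is $Z$, and those of level $m$ are points. Clusters of different levels are regarded as distinct.

For a cluster $I$ of level $l$, choose $a_I\in I$ and put $\D_I=\D(a_I,r_l)$. The circle $\partial\D_I$ is $ct^{-\eta}$-clear. Let $\Omega_I$ be $\D_I$ minus the discs of level $l+1$, and define
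$$
X_I=\dot a_I+\frac{\nu_I}t(z-a_I),\qquad
\nu_I=\nu_{l+1}\ \text{ if }l<m,\qquad\nu_I=0\ \text{ if }l=m .
$$
We add one more index $I=\infty$, with $\Omega_\infty=\C\setminus\D_Z$, $X_\infty=\dot a_Z$ and $\nu_\infty=0$. The sets $\Omega_I$ partition $\C$. With $Y_I=\dot v+dv(X_I)$ we have
\begin{equation}\label{split}
\dot E=\sum_I\int_{\Omega_I}\langle\tau(v),dv(X_I)\rangle-\sum_I\int_{\Omega_I}\langle\tau(v),Y_I\rangle .
\end{equation}
By (\ref{puis}), if $I$ has level $l<m$, then
\begin{equation}\label{drift}
|X_I(a)-\dot a|\leq Cr_{l+1}t^{\eta-1}\qquad(a\in I).
\end{equation}

The fields $X_I$ are conformal. By the divergence theorem, the first sum in (\ref{split}) is the sum over all clusters of $\int_{\partial\D_I}S(\mathbf n,X_I-X_{I'})$, where $\Omega_{I'}$ is the region just outside $\D_I$. If $I$ has level $l$, then by (\ref{drift}) the field $X_I-X_{I'}$ is a constant of size $O(r_lt^{\eta-1})$ plus a real multiple of $z-a_I$ with coefficient $O(1/t)$. By (\ref{b2}), the first sum is at most
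$$
C\delta t^{\eta-1}+C\delta t^{-1}(t^{\eta/2}+\delta^{1/2})\leq C\delta t^{\epsilon-1}.
$$

By (\ref{b1}), $\int|\tau(v)|\leq C\delta|\log t|$. So it remains to show that $\sup_{\Omega_I}|Y_I|\leq Ct^{\epsilon-1}$. Choose a subanalytic curve $z(t)\in\Omega_I\setminus Z$ on which $|Y_I|$ is at least half of its supremum. Let $a\in Z$ be a nearest point to $z(t)$, and let $\nu$ be the leading exponent of $z-a$. Along the curve
$$
Y_I=\frac d{dt}\big[v_t(z(t))\big]+dv\big(X_I(z)-\dot z\big).
$$
The first term is $O(t^{\epsilon-1})$, being the derivative of a bounded Puiseux series. For the second,
$$
X_I(z)-\dot z=\big(X_I(a)-\dot a\big)+\frac{\nu_I-\nu}t(z-a)+O(\rho t^{\epsilon-1}).
$$
Here $X_I(a)-\dot a=O(\rho t^{\eta-1})$. For a level $l<m$ this follows from (\ref{drift}), because $a\in I$ and $\rho\geq r_{l+1}/2$. At level $m$ the term is zero. For $I=\infty$ it is $O(t^{\nu_1-1})$, while $\rho\geq r_0/2$.

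Since $\rho|\nabla v|\leq K$, only the term containing $\nu_I-\nu$ is left. If $\nu$ is one of $\nu_1,\dots,\nu_m$, then $z\in\Omega_I$ forces $\nu=\nu_I$, and this term vanishes. If not, the circle $\Gamma(a,\rho)$ is $t^{-\epsilon}$-clear, and (\ref{b2}) gives $\rho|\nabla v|\leq K(t^{\epsilon/2}+\delta)$ on it. In both cases the required bound follows. \hfill Q.E.D.

\medskip
To pass from curves to all of $T$ we recall two known results.

(a) If a subanalytic function on $T\times\R^2$ is integrable on every fibre, then its fibre integral is a polynomial in finitely many subanalytic functions on $T$ and logarithms of positive subanalytic functions ([CLR]; [CM], Theorem 1.3).

(b) Let finitely many subanalytic functions on $T$ be given. Then $T$ is covered by the images of finitely many subanalytic maps $(0,1)^m\to T$, with varying $m\geq0$, under which each function becomes either zero or a monomial with integer exponents times a unit. A unit is a nowhere vanishing analytic function on a neighbourhood of $[0,1]^m$.

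Statement (b) is a form of Hironaka's rectilinearization theorem. One partitions $T$ and replaces the large coordinates and functions by their reciprocals, so that the joint graph is bounded. Then one applies Theorem 0.2 of [BM] to the graph, and Corollary 4.9 of [BM] on each quadrant.

\begin{proposition}\label{alg}
There are a finite set $\mathcal E_0$ and constants $C,\epsilon>0$, depending on $K,d,G$, such that every $(K,\delta)$-balanced $v\in\mathcal R_d$ satisfies
$$
\dist(E(v),\mathcal E_0)\leq C\delta^{1+\epsilon}.
$$
\end{proposition}

{\it Proof:} By (a) and (b) it suffices to work on one cube $(0,1)^m$, where $\delta$ is $\prod x_j^{k_j}$ times a unit and
$$
E=\sum_\mu E_\mu(x)\prod_j(\log x_j)^{\mu_j}.
$$
The sum is finite, and each $E_\mu$ is an analytic function near the closed cube divided by a monomial. The $k_j$ are nonnegative because $\delta$ is bounded. Distinct products of logarithms are linearly independent over such coefficients. So a bound for $E$ along all lines parallel to the $x_j$-axis can be read off term by term from the expansion in $x_j$ and $\log x_j$.

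Let $x_j\to0$ with the other variables fixed. Then $E$ stays bounded. This follows from Proposition \ref{curve} if $k_j>0$, and from $E\leq C\log(1/\delta)$ if $k_j=0$. Hence the $E_\mu$ have no poles, and $x_j$ divides $E_\mu$ whenever $\mu_j>0$. In particular $E$ extends continuously to the closed cube. Let $E_*$ be its value at the origin. If all $k_j$ vanish, then $\delta$ is bounded below and we are done.

Suppose $k_j>0$, and write $x=(x_j,x')$. On a curve $x_j=t^2$, $x'=x_0'+ty$, Proposition \ref{curve} gives $E=E(0,x_0')+O(t^2)$. The expansion gives $E=E(0,x_0'+ty)+o(t)$. So the restriction of $E$ to the open face $x_j=0$ has zero derivative, and it equals $E_*$.

Applied to the lines parallel to the $x_j$-axis, Proposition \ref{curve} now gives $E-E_*=o(x_j^{k_j})$. Thus every coefficient of $E-E_*$ is divisible by $x_j^{k_j+1}$. This holds for all $j$ with $k_j>0$, and each logarithm of another variable is accompanied by that variable. Therefore
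$$
|E-E_*|\leq C\prod_{k_j>0}x_j^{k_j+1/2}\leq C\delta^{1+\epsilon},\qquad\epsilon=\frac1{2\max k_j}.
$$
We take for $\mathcal E_0$ the set of the numbers $E_*$ of the finitely many cubes. \hfill Q.E.D.

\medskip
Together these propositions give the inequality announced in the introduction.

\begin{proposition}\label{loj}
Suppose that $N$ is a compact symmetric space and $\Lambda>0$. There are a finite set $\mathcal E$, a constant $C$ and $\gamma\in(\frac12,1)$ such that every stationary $u:B_1\to N$ with $\Theta(0)\leq\Lambda$ satisfies
$$
\dist(\Theta(0),\mathcal E)\leq C(\Theta(0)-\Theta(4))^\gamma .
$$
\end{proposition}

{\it Proof:} We may assume that $\Theta(0)-\Theta(4)$ is small. Take any small $\delta>0$ with $\delta^2\geq\Theta(0)-\Theta(4)$. Propositions \ref{slice} and \ref{rational} give at most $K$ maps $v_i\in\mathcal R_d$ which are $(2K,\delta')$-balanced and satisfy $|\Theta(0)-\sum E(v_i)|\leq C\delta'^2$. Let $\mathcal E_0$ and $\epsilon<1$ be given by Proposition \ref{alg} for $2K$ and $d$. Let $\mathcal E$ be the set of sums of at most $K$ elements of $\mathcal E_0$, repetitions allowed. Then
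$$
\dist(\Theta(0),\mathcal E)\leq C\delta'^{1+\epsilon}\leq C\delta^{1+\epsilon/2}.
$$
Letting $\delta^2$ decrease to $\Theta(0)-\Theta(4)$, we obtain the assertion with $\gamma=\frac12+\frac\epsilon4$. \hfill Q.E.D.

\medskip
As in [HL], decay of the excess yields an integral bound for the velocity.

\begin{proposition}\label{L1}
Suppose that $N$ is a compact symmetric space and that $u$ is stationary near $x_0$. Let $\Theta_\infty=\lim_{s\to\infty}\Theta(s)$. Then there are $C$ and $\beta>0$ such that for large $s$
$$
\Theta(s)-\Theta_\infty\leq Cs^{-1-2\beta},\qquad\int_s^\infty k^{1/2}\leq Cs^{-\beta}.
$$
If $u$ is stationary on $\R^3$ and $\Theta$ is bounded, the corresponding estimates hold as $s\to-\infty$.
\end{proposition}

{\it Proof:} We apply Proposition \ref{loj} to the rescalings of $u$. It shows that $\Theta_\infty\in\mathcal E$, and for large $s$ this is the point of $\mathcal E$ nearest to $\Theta(s)$. So for large $j$ the numbers $y_j=|\Theta(4j)-\Theta_\infty|$ satisfy
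$$
y_{j+1}\leq C(y_j-y_{j+1})^\gamma .
$$
We may assume they are all positive. Put $p=\gamma/(1-\gamma)=1+2\beta$, so that $\beta>0$. Then $y_{j+1}^{-1/p}-y_j^{-1/p}\geq c>0$. This follows from the mean value theorem if $y_{j+1}\geq y_j/2$, and from the boundedness of $y_j$ otherwise. Hence $y_j\leq Cj^{-p}$, which is the first estimate. By the Cauchy--Schwarz inequality,
$$
\int_s^\infty k^{1/2}\leq\sum_{j\geq0}(2^js)^{1/2}\Big(\int_{2^js}^{2^{j+1}s}k\Big)^{1/2}
\leq C\sum_{j\geq0}(2^js)^{-\beta}\leq Cs^{-\beta}.
$$
For $s\to-\infty$, the numbers $|\Theta(-4j)-\Theta_{-\infty}|$ satisfy the same recursion. \hfill Q.E.D.

\medskip
We come to the uniqueness theorem.

\begin{theorem}\label{main}
Suppose that $N$ is a compact Riemannian symmetric space, that $u:\Omega\subset\R^3\to N$ is a stationary harmonic map, and that $x_0\in\Omega$. Then there are a smooth harmonic map $\varphi:S^2\to N$, finitely many rays $L_j$ from the origin (possibly none), and numbers $m_j,\beta,C>0$ such that the following hold as $r\to0$, with $\bar\varphi(x)=\varphi(x/|x|)$.

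(i) $\|u_r-\varphi\|_{L^2(S^2)}\leq C|\log r|^{-\beta}$, and $u_r\to\bar\varphi$ weakly in $W^{1,2}_{loc}(\R^3)$.

(ii) As Radon measures,
$$
\tfrac12|Du_r|^2dx\ \to\ \tfrac12|D\bar\varphi|^2dx+\sum_jm_j\mathcal H^1|_{L_j}.
$$

(iii) $u_r\to\bar\varphi$ smoothly on compact sets which avoid the origin and the rays.

In particular the tangent map and the tangent energy measure at $x_0$ are unique. If $\Omega=\R^3$ and $\sup_rr^{-1}\int_{B_r}|Du|^2<\infty$, the same statements hold as $r\to\infty$.
\end{theorem}

{\it Proof:} By Proposition \ref{L1}, the curve $s\mapsto u(s,\cdot)$ has finite length in $L^2(S^2)$. It converges to a limit $\varphi$ at the rate $s^{-\beta}$. The maps $u_r$ are bounded in $W^{1,2}_{loc}$ by monotonicity, so (i) follows.

Let $\phi\in C^1(S^2)$. The right side of (\ref{mono}) is bounded by $C(k+k^{1/2})$, which is integrable by Proposition \ref{L1}. Hence $\frac12\int\phi(|\nabla u|^2-|u_s|^2)$ has a limit $\mu(\phi)$ as $s\to\infty$. Also $\int_s^\infty k\to0$. It follows that the translates in $s$ of the measure $\frac12(|\nabla u|^2+|u_s|^2)\,ds\,d\omega$ converge to $ds\otimes\mu$, and that $\mu$ is a finite positive measure on $S^2$.

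Suppose that $\mu(\{\omega\})$ is smaller than a suitable fixed multiple of $\varepsilon_0^2$. Then there is $t>0$ such that Theorem \ref{reg} applies on $(s-t,s+t)\times B_t(\omega)$ for all large $s$. So the convergence is smooth near $\omega$. This covers all but finitely many points $\omega_j\in S^2$. Away from them $\varphi$ is harmonic and $\mu=\frac12|\nabla\varphi|^2d\omega$. Since $\varphi$ has finite energy, it extends smoothly to $S^2$ by the removable singularity theorem of Sacks and Uhlenbeck [SaU].

Let $L_j$ be the ray through $\omega_j$ and let $m_j=\mu(\{\omega_j\})$. Returning to Euclidean coordinates, we obtain (iii), and (ii) away from the origin. By monotonicity the energy of $u_r$ in $B_t$ is at most $Ct$, so (ii) holds on $\R^3$. For $r\to\infty$ we use the last part of Proposition \ref{L1} and argue in the same way. \hfill Q.E.D.

\vspace{.2in}
\begin{center}
{\large\bf REFERENCES}
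\end{center}
\footnotesize
\begin{description}
\item[{[B]}] F. Bethuel, On the singular set of stationary harmonic maps, Manuscripta Math. {\bf 78} (1993), 417-443.

\item[{[BM]}] E. Bierstone and P. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES {\bf 67} (1988), 5-42.

\item[{[CLR]}] G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. {\bf 44} (2000), 884-888.

\item[{[CM]}] R. Cluckers and D. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, Duke Math. J. {\bf 156} (2011), 311-348.

\item[{[CR]}] R. Caniato and T. Rivi\`ere, The unique tangent cone property for weakly holomorphic maps into projective algebraic varieties, Duke Math. J. {\bf 172} (2023).

\item[{[DM]}] L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. {\bf 84} (1996), 497-540.

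\item[{[E]}] L. C. Evans, Partial regularity for stationary harmonic maps into spheres, Arch. Rational Mech. Anal. {\bf 116} (1991), 101-113.

\item[{[HL]}] X. Han and J. Li, The mean curvature flow approach to the symplectic isotopy problem, Int. Math. Res. Not. (2005), 1611-1620.

\item[{[JLY]}] W. Jiang, C. Li and W. Yu, Prescribed singular sets for stationary harmonic maps, arXiv:2609.21443.

\item[{[L]}] F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, Ann. of Math. {\bf 149} (1999), 785-829.

\item[{[LR]}] F.-H. Lin and T. Rivi\`ere, Energy quantization for harmonic maps, Duke Math. J. {\bf 111} (2002), 177-193.

\item[{[LW]}] S. Li and Z. Wang, A stationary harmonic map with a nonstationary tangent map, arXiv:2610.17938.

\item[{[NV]}] A. Naber and D. Valtorta, Energy identity for stationary harmonic maps, arXiv:2401.02242.

\item[{[P]}] P. Price, A monotonicity formula for Yang-Mills fields, Manuscripta Math. {\bf 43} (1983), 131-166.

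\item[{[PS]}] A. Pressley and G. Segal, Loop Groups, Oxford University Press, 1986.

\item[{[R]}] M. Rupflin, \L ojasiewicz inequalities for almost harmonic maps near simple bubble trees, arXiv:2101.05527.

\item[{[S]}] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. {\bf 118} (1983), 525-571.

\item[{[SaU]}] J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, Ann. of Math. {\bf 113} (1981), 1-24.

\item[{[Se]}] G. Segal, Loop groups and harmonic maps, Advances in Homotopy Theory, London Math. Soc. Lecture Note Ser. {\bf 139} (1989), 153-164.

\item[{[SU]}] R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, J. Diff. Geom. {\bf 17} (1982), 307-335.

\item[{[T]}] P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, Ann. of Math. {\bf 159} (2004), 465-534.

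\item[{[U]}] K. Uhlenbeck, Harmonic maps into Lie groups (classical solutions of the chiral model), J. Diff. Geom. {\bf 30} (1989), 1-50.

\item[{[V]}] G. Valli, On the energy spectrum of harmonic 2-spheres in unitary groups, Topology {\bf 27} (1988), 129-136.

\item[{[W]}] B. White, Nonunique tangent maps at isolated singularities of harmonic maps, Bull. Amer. Math. Soc. {\bf 26} (1992), 125-129.

\item[{[Wa]}] A. Waldron, \L ojasiewicz inequalities for maps of the 2-sphere, arXiv:2312.16686.
\end{description}
\end{document}
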